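\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\step}[1]{\medskip\noindent\underline{\scshape Step #1}.}
\newcommand{\remark}{\medskip\noindent\textbf{Remark}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title{On the Multiplicity of Eigenvalues\\ and the Width of a Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the multiplicity of a Laplace eigenvalue $\lambda$ of a closed
surface by $C(1+w\sqrt{\lambda})$, where $w$ is the Urysohn width and $C$
is polynomial in the total absolute curvature. It follows that the $k$-th
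eigenvalue has multiplicity at most $C\sqrt{k}$. For surfaces of
nonnegative curvature the constant is universal, and the estimate is sharp
however thin the surface is. For these surfaces this settles a problem of
Hassannezhad, Kokarev and Polterovich. The main tool is a Carleman
estimate on cylinders of arbitrary length, which we derive from a
Poincar\'e type inequality on small squares.
\end{abstract}

\section{Introduction and Main Results}
Throughout, $(M,g)$ is a smooth closed connected surface with Gaussian
curvature $K$. We write $0=\lambda_0<\lambda_1\leq\lambda_2\leq\ldots$ for
the spectrum of $-\Delta$, and $m(\lambda)$ for the multiplicity of an
eigenvalue $\lambda$.

Two kinds of upper bounds on $m(\lambda_k)$ are classical. Those which
come from nodal sets do not depend on the metric, but they are linear in
$k$. The one which comes from Weyl's law is of order $\sqrt{k}$, as on the
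round sphere, but its constant depends on the metric. We show that a bound
on the total curvature is enough to make the order $\sqrt k$ uniform.

Set
$$\beta=2+\int_M|K|\,\dif A\,.$$
The \emph{Urysohn width} $w=w(M)$ is the infimum of the numbers $r$ for
which $M$ has a finite open cover by sets of diameter $\leq r$, with no
point in three of the sets. Equivalently, one asks for a continuous map
from $M$ to a graph with fibers of diameter $\leq r$. The letters $c$ and
$C$ stand for positive \emph{absolute} constants, which may change from
line to line. Our main result is

\begin{theorem}\label{thm:width}
For every closed surface and every eigenvalue $\lambda$,
$$m(\lambda)\leq\beta^{C}\bigl(1+w\sqrt{\lambda}\bigr)\,.$$
\end{theorem}

In terms of the index we obtain

\begin{theorem}\label{thm:index}
For every closed surface and every $k\geq1$,
$$m(\lambda_k)\leq\beta^{C}\sqrt{k}\,.$$
\end{theorem}

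For convex surfaces the result takes the following sharp form.

\begin{theorem}\label{thm:convex}
If $K\geq0$, then $m(\lambda_k)\leq C\sqrt k$ for all $k\geq 1$, and
\begin{equation}\label{ineq:convex}
m(\lambda)\leq C\Bigl(1+\frac{\Area(M)}{\diam(M)}\sqrt{\lambda}\Bigr)\,.
\end{equation}
Conversely, for all integers $p,n\geq1$ there is a smooth sphere of
revolution with $K\geq0$, $2\leq\diam\leq4$ and $10/p\leq\Area\leq15/p$,
on which $\lambda=np(np+1)$ has multiplicity at least $2n+1$.
\end{theorem}

\subsection{Upper Bound}
Theorem~\ref{thm:width} bounds the multiplicity by the number of
wavelengths across the surface. The length of the surface plays no role.
This is a property of exact multiplicities, which clusters of eigenvalues
do not share. For example, on the flat torus with sides $1$ and $D\gg1$,
about $\sqrt{D}$ eigenvalues satisfy $2\pi\leq\sqrt\lambda\leq2\pi+1/D$.

The proof is given in \S\ref{sec:upper}. We cover $M$ by a controlled
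number of conformal cylinders, which may be arbitrarily long
(\S\ref{sec:cover}). On each of them we show that a few linear conditions
force an eigenfunction to be small away from the ends
(\S\ref{sec:cylinder}). Since the curvature is bounded only in $L^1$, we
have no pointwise control on the coefficients of the equation. This is
where the Poincar\'e type inequality of \S\ref{sec:poinca} enters.

\subsection{Lower Bound}
The surfaces in Theorem~\ref{thm:convex} are constructed in
\S\ref{sec:lower}. On them the right hand side of~(\ref{ineq:convex}) is
at most $Cn$, for every $p$. The round sphere shows that the exponent of
$k$ in Theorem~\ref{thm:index} is optimal. Some power of $\beta$ is also
needed there, since B.~Colbois and Y.~Colin de Verdi\`ere~\cite{col-cdv}
constructed hyperbolic surfaces of every large genus with
$m(\lambda_1)\geq c\sqrt\beta$. We do not determine the best power.

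\subsection{A Short Background}
S.~Y.~Cheng~\cite{cheng} bounded $m(\lambda_k)$ in terms of $k$ and the
genus. G.~Besson~\cite{besson} and N.~Nadirashvili~\cite{nadir} made the
bound linear; see~\cite{ber-hel} for a survey. T.~Hoffmann-Ostenhof,
P.~Michor and N.~Nadirashvili \cite[Remarks~2.3]{hmn} asked whether bounds
of this kind can be improved to a square root. Recently, Z.~Chen,
C.-G.~Long and S.~Zhang~\cite{clz} proved that $m(\lambda_k)\leq k+1$ on
the sphere for $k\geq2$. They also showed that this is attained by
Schr\"odinger operators and by plane domains, so in that generality there
is no square root bound.

For a fixed metric, the sharp remainder in Weyl's law~\cite{hormander}
gives $m(\lambda_k)\leq C(g)\sqrt k$. A.~Hassannezhad, G.~Kokarev and
I.~Polterovich~\cite{hkp} proved that on a closed $n$-manifold with Ricci
curvature $\geq-(n-1)\kappa$,
$$m(\lambda_k)\leq
C(n)\bigl(k+\mathrm{Vol}(M)(\kappa^{n/2}+\mathrm{inj}(M)^{-n})\bigr)\,.$$
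Their Open Problem~2 asks whether $k$ can be replaced here by $k^{1-1/n}$.
For $n=2$ and $\kappa=0$, Theorem~\ref{thm:convex} says that it can, and
that the injectivity radius can be dropped as well. For $n=2$ and
$\kappa>0$ we have $\beta\leq2+4\pi+2\kappa\Area(M)$. Hence
Theorem~\ref{thm:index} again gives the exponent $1/2$ with no injectivity
radius, although $\kappa\Area(M)$ now enters as a factor and not as an
additive term. We do not treat $n\geq3$.

Two further results are close in spirit. D.~Ferus, K.~Leschke, F.~Pedit
and U.~Pinkall~\cite{flpp} bounded the multiplicity of a Dirac eigenvalue
$\mu$ on any two-sphere by $C|\mu|\sqrt{\Area}$, using quaternionic
function theory. Q.~Hu~\cite{hu} proved the simplicity of low eigenvalues
when the width is small compared with the diameter.

\section{The Upper Bound on the Multiplicity}\label{sec:upper}
Here we deduce the upper bounds from two theorems on cylinders. As in the
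work of T.~Colding and W.~Minicozzi~\cite{col-min}, we estimate the
dimension of a space of solutions by finding linear conditions which only
the zero solution satisfies.

Let $\TT=\RR/\ZZ$. By a \emph{cylinder} we mean $Z=[0,T]\times\TT$ with
$T\geq30$, with coordinates $(t,\theta)$. Derivatives, distances and
integrals on $Z$ are Euclidean. The \emph{core} of $Z$ is
$[15,T-15]\times\TT$. A \emph{ring} is a set $I\times\TT$, where $I$ is an
interval of length $\leq1$. For a smooth function $V\geq0$ on $Z$ we put
$$\bar V(t)=\int_\TT V(t,\theta)\,\dif\theta\,,\qquad
[V]=\max\bar V+
\sum_{j\geq0}\|\nabla(V-\bar V)\|_{L^{3/2}(Z\cap\{j\leq t\leq j+1\})}\,.$$

\step{1} We may assume in Theorem~\ref{thm:width} that $M$ is orientable.

Indeed, eigenfunctions lift to the orientation cover $\tilde M$, and
$\beta(\tilde M)\leq2\beta$. The preimage of a set of diameter $\leq r$
lies in two closed balls of radius $r$, so its components have diameter
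$\leq4r$. Hence $w(\tilde M)\leq4w$.

\step{2} We cover $M$ by cylinders, using the following theorem. It is
proved in \S\ref{sec:cover}.

\begin{theorem}\label{thm:cover}
Let $M$ be orientable. There is a finite set $X\subset M$ such that every
compact subset of $M\setminus X$ is covered by the cores of at most
$\beta^C$ embedded cylinders, on each of which
$$g=e^{2\phi}(\dif t^2+\dif\theta^2)\,,\qquad[e^{2\phi}]\leq C\beta^6w^2\,.$$
\end{theorem}

The eigenspace $E$ of $\lambda$ has finite dimension, so its unit ball in
the maximum norm is equicontinuous. Therefore there is a compact set
$M'\subset M\setminus X$ with
\begin{equation}\label{ineq:Mprime}
\max_M|u|\leq\tfrac32\max_{M'}|u|\qquad\text{for all }u\in E\,.
\end{equation}
We apply Theorem~\ref{thm:cover} to $M'$.

\step{3} On each cylinder, $u\in E$ solves $\Delta u+Vu=0$ with
$V=\lambda e^{2\phi}$. Thus $[V]\leq C\beta^6w^2\lambda$. In
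\S\ref{sec:cylinder} we prove

\begin{theorem}\label{thm:cylinder}
Let $V\geq0$ be smooth on a cylinder $Z$. There are at most
$C(1+[V]^{1/2})$ linear functionals on $C^\infty(Z)$ with the following
property. If they all vanish on a real solution $u$ of $\Delta u+Vu=0$,
then $|u|\leq\frac12\max_Z|u|$ on the core of $Z$.
\end{theorem}

\step{4} Collecting the functionals of all the cylinders, we get at most
$\beta^C(1+w\sqrt\lambda)$ linear functionals on $E$. If they vanish on
$u$, then by~(\ref{ineq:Mprime}) $\max_M|u|\leq\frac34\max_M|u|$, and so
$u=0$. This proves Theorem~\ref{thm:width}.

\step{5} We quote three inequalities for closed surfaces.
\begin{itemize}
\item[(a)] $w^2\leq C\Area(M)$ (L.~Guth~\cite{guth}).
\item[(b)] $\lambda_k\Area(M)\leq C(\gamma+1)k$, where $\gamma$ is the
genus of $M$ or of its orientation cover (N.~Korevaar~\cite{korevaar};
see~\cite{knpp} for the non-orientable case).
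\item[(c)] If $K\geq0$, then $w\cdot\diam(M)\leq C\Area(M)$
(G.~Perelman~\cite{perelman}).
\end{itemize}
By the Gauss--Bonnet formula $\gamma+1\leq\beta$. So (a) and (b) give
$w\sqrt{\lambda_k}\leq C\sqrt{\beta k}$, and Theorem~\ref{thm:index}
follows. If $K\geq0$, then $\beta\leq2+4\pi$, and with (c) we obtain both
upper bounds in Theorem~\ref{thm:convex}. \qed

\section{Solutions on a Long Cylinder}\label{sec:cylinder}
This section contains the proof of Theorem~\ref{thm:cylinder}. It rests on
a weighted energy identity of the type used by S.~Agmon~\cite{agmon}.
Exponential weights with a parameter of size $\sqrt\lambda$ were applied
to eigenfunctions by H.~Donnelly and C.~Fefferman~\cite{don-fef}.

Put $W=V-\bar V$, $a=1+[V]^{1/2}$ and $\tau=A_0a$. We will choose absolute
constants in the following order: a small $\eps$, and large $A_1$, $A_2$,
$A_0$. Until the final count, $C$ does not depend on them.

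\step{1} We choose the slope of the weight so as to cancel $\bar V$.

Let $\omega(t)$ be the $L^{3/2}$ norm of $\nabla W$ on
$Z\cap([t-2,t+2]\times\TT)$. Then $\int_0^T\omega\leq5a^2$. Put
$$q(t)=\tau^2-A_1\int_0^t\omega\,.$$
For large $A_0$ we have $\tau^2/4\leq q-\bar V\leq q\leq\tau^2$. Let $p_+$
solve
$$p_+'+p_+^2=q-\bar V\,,\qquad p_+(0)=\tau\,.$$
The interval $[\tau/2,\tau]$ is invariant under this equation, so
$\tau/2\leq p_+\leq\tau$ on $[0,T]$. The same construction, carried out in
the variable $T-t$, gives a function $p_-$ with the same bounds.

\step{2} We choose a circle $\{t=t_0\}$ along which to cut $Z$.

Define $t_*$ by $\int_0^{t_*}p_-=\int_{t_*}^Tp_+$. Then
$T/3\leq t_*\leq2T/3$. On a ring of length one $W$ has mean zero, and the
Sobolev--Poincar\'e inequality gives
\begin{equation}\label{ineq:L3}
\|V\|_{L^3}\leq\max\bar V+C\|\nabla W\|_{L^{3/2}}\leq C\tau^2\,.
\end{equation}
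Let $V^*(t)=\max_\theta V(t,\theta)$. We have
$V^*(t)^2\leq\int_\TT(V^2+2V|W_\theta|)\,\dif\theta$, so by H\"older's
inequality $\int_{t_*-1}^{t_*+2}(V^*)^2\leq C\tau^4$. By the
Hardy--Littlewood maximal theorem there is $t_0\in[t_*,t_*+1]$ such that
\begin{equation}\label{ineq:maximal}
\int_{t_0-s}^{t_0+s}(V^*)^2\,\dif t\leq Cs\tau^4
\qquad\text{for }0<s\leq1\,.
\end{equation}
We write $\oint$ for the integral over the circle $\{t=t_0\}$.

\step{3} Put $\rho(t)=\exp\int_{t_0}^tp_+$ for $t\geq t_0$, and
$\rho(t)=\exp\int_t^{t_0}p_-$ for $t\leq t_0$. By the choice of $t_*$,
\begin{equation}\label{ineq:balance}
e^{-2\tau}\rho(0)\leq\rho(T)\leq\rho(0)\,.
\end{equation}
Let $\chi(t)$ be a cutoff supported in $(3,T-3)$, equal to $1$ on
$[4,T-4]$, with $|\chi'|+|\chi''|\leq C$. Given a solution $u$, set
$$v=\chi u/\rho\,,\qquad f=(2\chi'u_t+\chi''u)/\rho\,.$$
Let $Z_+=[t_0,t_0+N]\times\TT$, where $N$ is the integer with
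$T-3\leq t_0+N<T-2$. On $Z_+$ we have
\begin{equation}\label{eqn:v}
\Delta v+2p_+v_t+Uv=f\,,\qquad U=q+W\,.
\end{equation}
Notice that $U=q-\bar V+V\geq\tau^2/4$.

\step{4} We divide $Z_+$ into squares by a stopping rule, following
M.~Birman and M.~Solomyak~\cite{bir-sol}.

Let $H=|\nabla W|+A_1\omega$, extended periodically in $\theta$. Then
$|\nabla U|\leq H$. For a square $Q$ of side $\ell$, let $3Q$ be the
concentric square of side $3\ell$, and put
$$F(Q)=\ell^{2/3}\|H\|_{L^{3/2}(3Q)}\,,\qquad
G(Q)=\ell^{2/3}\|\nabla W\|_{L^{3/2}(3Q)}\leq F(Q)\,.$$
Start with the $N$ unit squares of $[t_0,t_0+N]\times[0,1]$, and cut a
square into four whenever $F(Q)>\eps\tau$. Since $H$ is bounded, the
process stops. We call a final square \emph{small} if its side is less
than one. We claim:
\begin{itemize}
\item[(i)] there are at most $C\tau/\eps$ small squares;
\item[(ii)] the sides of two final squares which touch differ by a factor
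of at most two.
\end{itemize}

\begin{proof}
For an initial square $R$ put $x_R=F(R)/(\eps\tau)$. Then
$$\sum_Rx_R\leq\frac{C(1+A_1)a^2}{\eps\tau}\leq\frac{\tau}{\eps}$$
if $A_0$ is large. A square $Q\subseteq R$ of side $\ell$ is cut only if
$\int_{3Q}H^{3/2}>(\eps\tau)^{3/2}/\ell$. So the number of such squares is
at most $\min(\ell^{-2},9\ell x_R^{3/2})$. The sum of these numbers over
dyadic $\ell$ is at most $Cx_R$, which gives (i).

Suppose that $Q'$ touches $Q$, and that its side is at most a quarter of
the side of $Q$. Then the parent $P$ of $Q'$ satisfies $3P\subseteq3Q$.
Hence $F(P)\leq F(Q)\leq\eps\tau$, and $P$ would not have been cut.
\end{proof}

\step{5} After imposing two linear conditions on $u$ for each small
square, we have
\begin{equation}\label{ineq:W}
\Bigl|\int_{Z_+}Wvv_t\Bigr|\leq
C\eps\tau\int_{Z_+}(v_t^2+\tau^{-2}f^2)
+C\int_{Z_+}\omega v^2+C\tau^2\oint v^2\,.
\end{equation}

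\begin{proof}
For a square $Q=I\times J$ of side $\ell$ we denote by $U_Q$ the mean of
$U$ over $Q$, and we put
$$N_Q(v)=\frac1\ell\int_J\max_{t\in I}v(t,\theta)^2\,\dif\theta\,.$$
We need the following lemma, whose proof is postponed to
\S\ref{sec:poinca}.

\begin{lemma}\label{lem:poinca}
Let $U\in C^1(Q)$, $v\in C^2(Q)$ and
$b=\ell^{2/3}\|\nabla U\|_{L^{3/2}(Q)}$.
\begin{itemize}
\item[\textup{(a)}] $\int_Q(U-U_Q)^2v^2\leq Cb^2N_Q(v)$.
\item[\textup{(b)}] There are two linear functionals, depending only on
$Q$, and an absolute constant $\eps_0>0$ with the following property. If
the functionals vanish on $v$, and if $U\geq\tau^2/4$ and $b\leq\eps_0\tau$
for some $\tau>0$, then
$$N_Q(v)\leq C\int_Q\bigl(v_t^2+\tau^{-2}(\Delta v+Uv)^2\bigr)\,.$$
\end{itemize}
\end{lemma}

Summing over the final squares, we write
$$\int_{Z_+}Wvv_t=\sum_Q\int_Q(W-W_Q)vv_t+\frac12\sum_QW_Q\int_Q(v^2)_t\,.$$
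By Lemma~\ref{lem:poinca}(a), applied to $W$, a term of the first sum is
at most $CG(Q)(N_Q(v)+\int_Qv_t^2)$ in absolute value.

In the second sum we integrate in $t$. We get integrals of $v^2$ over
segments on which $t$ is constant. There is no contribution from
$t=t_0+N$, where $v=0$. On $t=t_0$ the coefficients are bounded by
$C\tau^2$, by $|W|\leq V^*$ and~(\ref{ineq:maximal}). Every other segment
separates two squares $Q$ and $Q'$, and we charge it to the larger one,
say $Q$. Then $Q'\subseteq3Q$. By (ii) and the $L^1$ Poincar\'e inequality
on $3Q$, the coefficient is at most
$$|W_Q-W_{Q'}|\leq\frac C\ell\int_{3Q}|\nabla W|\leq\frac{CG(Q)}{\ell}\,.$$
So the segments charged to $Q$ contribute at most $CG(Q)N_Q(v)$.
Altogether,
$$\Bigl|\int_{Z_+}Wvv_t\Bigr|\leq
C\sum_QG(Q)\Bigl(N_Q(v)+\int_Qv_t^2\Bigr)+C\tau^2\oint v^2\,.$$

Every final square has $G(Q)\leq F(Q)\leq\eps\tau$, and we take
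$\eps\leq\eps_0$. On a small square we impose the two conditions of
Lemma~\ref{lem:poinca}(b), which are linear in $u$. By~(\ref{eqn:v}) they
give $N_Q(v)\leq C\int_Q(v_t^2+\tau^{-2}f^2)$. On a unit square we impose
nothing. There we use the trivial bound $N_Q(v)\leq2\int_Q(v^2+v_t^2)$,
and the fact that $G(Q)\leq3\omega(t)$ at every point of $Q$.
Inequality~(\ref{ineq:W}) follows.
\end{proof}

\step{6} Put $\En=\tau\int_Zv_t^2+\oint u_\theta^2$. Under the conditions
of Step~5, and the corresponding conditions on the side $t\leq t_0$,
\begin{equation}\label{ineq:energy}
\En\leq C\oint(u_t^2+\tau^2u^2)+\frac C\tau\int_Zf^2\,.
\end{equation}

To see this, multiply~(\ref{eqn:v}) by $v_t$ and integrate over $Z_+$.
Since $q'=-A_1\omega$, we obtain
$$\int_{Z_+}\Bigl(2p_+v_t^2+\frac{A_1}2\omega v^2\Bigr)
+\frac12\oint v_\theta^2
=\frac12\oint(v_t^2+qv^2)+\int_{Z_+}(f-Wv)v_t\,.$$
Recall that $2p_+\geq\tau$, and that $|fv_t|\leq\tau v_t^2/4+f^2/\tau$. We
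fix $\eps$ so small and $A_1$ so large that the terms with $v_t^2$ and
$\omega v^2$ in~(\ref{ineq:W}) are absorbed by the left hand side. On the
circle $t=t_0$ we have $v=u$ and $v_t=u_t-p_+u$. Adding the analogous
inequality for $t\leq t_0$ gives~(\ref{ineq:energy}).

\step{7} We require in addition that the Fourier coefficients of
$u(t_0,\cdot)$ and $u_t(t_0,\cdot)$ of order $|j|\leq A_2\tau$ vanish.
Then
\begin{equation}\label{ineq:carleman}
\tau^2\int_Zv_t^2\leq C\int_Zf^2\,.
\end{equation}

\begin{proof}
First, $\tau^2\oint u^2\leq A_2^{-2}\oint u_\theta^2\leq A_2^{-2}\En$. It
remains to treat $\oint u_t^2$.

On the band $B=\{|t-t_0|\leq1/\tau\}$ we have $\chi=1$ and
$1\leq\rho\leq e$. For $|t-t_0|\leq1/\tau$,
$$\int_\TT v(t,\theta)^2\,\dif\theta\leq
2\oint u^2+\frac2\tau\int_Zv_t^2\leq\frac{C\En}{\tau^2}\,.$$
Using $|u_t|\leq e(|v_t|+\tau|v|)$ and~(\ref{ineq:maximal}), we conclude
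that
\begin{equation}\label{ineq:band}
\int_B(\tau^2u_t^2+V^2u^2)\leq C\tau\En\,.
\end{equation}
Let $\Pi$ be the orthogonal projection in $L^2(\TT)$ onto the frequencies
$|j|>A_2\tau$, and let $y=\Pi u_t$. Then $\Delta y=-\partial_t\Pi(Vu)$.
Take a cutoff $0\leq\zeta(t)\leq1$ supported in $B$, with $\zeta(t_0)=1$
and $|\zeta'|\leq C\tau$. Integration by parts gives
$$\int|\nabla(\zeta y)|^2=\int\zeta'^2y^2
-\int\Pi(Vu)\bigl(\zeta(\zeta y)_t+\zeta\zeta'y\bigr)\,.$$
By the Cauchy--Schwarz inequality and~(\ref{ineq:band}),
$\int|\nabla(\zeta y)|^2\leq C\tau\En$. Since $y=u_t$ on $t=t_0$, and
$\zeta y$ contains only frequencies above $A_2\tau$,
$$\oint u_t^2\leq2\|\zeta y\|_{L^2}\|(\zeta y)_t\|_{L^2}
\leq\frac{1}{A_2\tau}\int|\nabla(\zeta y)|^2\leq\frac{C\En}{A_2}\,.$$
For large $A_2$ the first term on the right of~(\ref{ineq:energy}) is
therefore at most $\En/2$, and~(\ref{ineq:carleman}) follows.
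\end{proof}

\step{8} Let $u$ satisfy all the conditions above, with $\max_Z|u|=1$.

The function $f$ is supported on the two rings $3\leq t\leq4$ and
$T-4\leq t\leq T-3$. On them $\int|\nabla u|^2\leq C(1+\max\bar V)\leq
C\tau^2$ by Caccioppoli's inequality, and $\rho\geq e^{-6\tau}\rho(0)$
by~(\ref{ineq:balance}). Hence~(\ref{ineq:carleman}) gives
$\int_Zv_t^2\leq Ce^{12\tau}\rho(0)^{-2}$.

Let $14\leq t\leq T-14$. Put $s=T-t$ if $t\geq t_0$, and $s=t$ otherwise.
Then $\rho(t)\leq e^{-\tau s/2}\rho(0)$. As $v$ vanishes at both ends of
$Z$,
$$\int_\TT u(t,\theta)^2\,\dif\theta\leq\rho(t)^2\,s\int_Zv_t^2
\leq Cse^{-\tau(s-12)}\leq Ce^{-2\tau}\,.$$
Let $D$ be a disk of radius $1/4$ with center in the core.
By~(\ref{ineq:L3}) and interior elliptic regularity,
$\|u\|_{H^2(D)}\leq C\tau^2$. So by interpolation
$$\max_Du^2\leq C\|u\|_{L^2(D)}\|u\|_{H^2(D)}\leq C\tau^2e^{-\tau}\,,$$
and this is at most $1/4$ when $A_0$ is large. We have imposed at most
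$C(\eps^{-1}+A_2)A_0a$ linear conditions, as required. \qed

\section{A Poincar\'e Type Inequality}\label{sec:poinca}
We now prove Lemma~\ref{lem:poinca}. In part (b) we first control a
function of $\theta$ alone, and then integrate in the transversal
direction. The same scheme gives the planar Poincar\'e inequality of
Egorov and Kondratiev; see~\cite{mangoubi}. Here the equation supplies the
control in $\theta$, so $v_\theta$ does not appear on the right.

\begin{proof}[Proof of \textup{(a)}]
Let $\tilde U=U-U_Q$. If $\ell=1$, then by the H\"older and
Sobolev--Poincar\'e inequalities
$$\max_{\theta\in J}\int_I\tilde U^2\,\dif t\leq
\int_Q\bigl(\tilde U^2+2|\tilde U||U_\theta|\bigr)
\leq C\|\nabla U\|_{L^{3/2}(Q)}^2\,.$$
For general $\ell$, rescaling bounds the left hand side by $Cb^2/\ell$. We
multiply by $\max_tv^2$ and integrate over $J$.
\end{proof}

\begin{proof}[Proof of \textup{(b)}]
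Choose $\eta\geq0$, smooth and compactly supported inside $I$, with
$\int\eta=1$, $\eta\leq C/\ell$ and $|\eta'|\leq C/\ell^2$. Put
$$y(\theta)=\int_I\eta(t)v(t,\theta)\,\dif t\,.$$
The two functionals are the values of $y$ and $y'$ at the left endpoint of
$J$. Let $\kappa=\sqrt{U_Q}\geq\tau/2$ and $h=\Delta v+\kappa^2v$. Then
$$y''+\kappa^2y=\int_I\eta h\,\dif t+\int_I\eta'v_t\,\dif t\,.$$
Since the initial data vanish, $y$ is given by Duhamel's formula with the
kernel $\sin(\kappa s)/\kappa$, $0\leq s\leq\ell$. We bound the kernel by
$2/\tau$ in the first term, and by $\ell$ in the second. This yields
$$\max_J|y|\leq\frac{C}{\tau\ell}\int_Q|h|+\frac C\ell\int_Q|v_t|
\leq C\bigl(\tau^{-1}\|h\|_{L^2(Q)}+\|v_t\|_{L^2(Q)}\bigr)\,.$$
Also, $\max_t|v-y|^2\leq\ell\int_Iv_t^2\,\dif t$. Thus
$N_Q(v)\leq C\int_Q(v_t^2+\tau^{-2}h^2)$. Finally,
$h=\Delta v+Uv-(U-U_Q)v$. By (a) the last term contributes at most
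$C\eps_0^2N_Q(v)$, which is absorbed if $\eps_0$ is small.
\end{proof}

\section{Conformal Cylinders and the Width}\label{sec:cover}
It remains to prove Theorem~\ref{thm:cover}. We first construct the
cylinders, then estimate the conformal factor on them, and then compare
its size with $w$.

\subsection{The Covering}
Let $\gamma$ be the genus of $M$. By the Riemann--Roch theorem there is a
nonconstant meromorphic function $z$ on $M$ of degree
$d\leq\gamma+1\leq\beta$. We cover the part of $M$ where $|z|\leq1$. The
other part is treated in the same way using $1/z$.

Let $\nu$ be the image of the measure $|K|\,\dif A$ under $z$. It is
absolutely continuous and has mass $\leq\beta$. Let $\delta=c/\beta$, with
$c$ small. Cut $\CC$ by at most $C\beta^2$ vertical lines into strips and
half planes of mass $\leq\delta$, and do the same with horizontal lines.
Let $P$ consist of the crossing points of these lines, the finite critical
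values of $z$, and the origin. Then $|P|\leq C\beta^4$. A square with sides
parallel to the axes which misses $P$ must miss all the lines of one of
the two families. So it has mass $\leq\delta$. We include $z^{-1}(P)$ in
$X$.

Call an annulus $\{r_1\leq|x-x_0|\leq r_2\}\subset\CC$ \emph{admissible}
if $\{r_1/2<|x-x_0|<2r_2\}$ misses $P$. Its preimage has at most $d$
components. Each of them covers the annulus with some degree $n\leq d$,
and has conformal coordinates $(t,\theta)\in[0,T]\times\TT$ given by
\begin{equation}\label{eqn:coord}
z-x_0=r_1e^{2\pi n(t+i\theta)}\,.
\end{equation}
The square of side $|x-x_0|/2$ centered at a point $x$ of the annulus
misses $P$, and $Cn$ such squares cover the image of a ring. Hence, for
small $c$,
\begin{equation}\label{ineq:ringmass}
\int_R|K|\,\dif A\leq Cn\delta\leq\tfrac1{10}
\qquad\text{for every ring }R\,.
\end{equation}
Let $L_0=\lceil\log\beta\rceil$ and $L=L_0+15$. Our cylinders will be the
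sets $Z=[L_0,T-L_0]\times\TT$, whose cores are $[L,T-L]\times\TT$.

Put $\Lambda_1=e^{2\pi L}\leq\beta^C$ and $\Lambda=\Lambda_1^d$. Given
$s_0>0$, we have to cover the preimages of the points $x$ with $|x|\leq1$
and $\dist(x,P)\geq s_0$. Fix $p\in P$, and consider those $x$ for which
$p$ is a nearest point of $P$. They satisfy $s_0\leq|x-p|\leq1$. Say that
$s\in[s_0,1]$ is \emph{free} if no $p'\in P$ satisfies
$s/(2\Lambda)<|p'-p|<2\Lambda s$.

The free radii form at most $|P|$ intervals $[s_1,s_2]$. For each of them
the annulus $\{s_1/\Lambda\leq|x-p|\leq\Lambda s_2\}$ is admissible, and
its cores cover the preimage of $\{s_1\leq|x-p|\leq s_2\}$.

The other radii lie in at most $C|P|\log\Lambda\leq\beta^C$ intervals
$[s,2s]$. For each of them, we cover the points $x$ under consideration by
$C\Lambda_1^2$ disks of radius $\sigma=s/(10\Lambda_1)$, with centers at
distance $\geq s$ from $P$. Such a disk lies in
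$\{\sigma\leq|x-x_0|\leq3\sigma\}$, where $x_0$ is at distance $2\sigma$
from its center. The whole disk $\{|x-x_0|\leq6\sigma\Lambda_1\}$ misses
$P$. So the annulus $\{\sigma/\Lambda_1\leq|x-x_0|\leq3\sigma\Lambda_1\}$
is admissible, all the degrees $n$ are equal to one, and its cores cover
the preimage of the small disk.

In total we have used at most $\beta^C$ cylinders, independently of $s_0$.

\subsection{The Conformal Factor}
Fix a component $[0,T]\times\TT$ as above, and write
$g=e^{2\phi}(\dif t^2+\dif\theta^2)$ on it. Then $-\Delta\phi=\mu$, where
$\mu=Ke^{2\phi}$ and $\int|\mu|\leq\beta$. Put
$\tilde\phi=\phi-\bar\phi$ and $r=\max_Ze^{\bar\phi}$. We claim that on $Z$
\begin{equation}\label{ineq:factor}
[e^{2\phi}]\leq C\beta^2r^2\,.
\end{equation}

\step{1} We have $\int_R|\tilde\phi|\leq C\beta$ for every ring $R$, and
\begin{equation}\label{ineq:slope}
|\bar\phi'|\leq C\beta\,.
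\end{equation}

We use G.~Stampacchia's truncation argument~\cite{stampacchia}.
By~(\ref{eqn:coord}), the formula $g=e^{2\phi}|\dif z/(2\pi n(z-x_0))|^2$
extends $\phi$ to $M$, with logarithmic singularities at the zeros and
poles of $\dif z/(z-x_0)$. There are at most $2d$ poles, all simple, and
hence at most $2d+2\gamma-2$ zeros, counted with multiplicity. So the
Laplacian of $\phi$ is a measure on $M$ of total variation $\leq C\beta$.

Let $R$ have length one, let $\phi_R$ be a median of $\phi$ on $R$, and
let $\psi$ be the truncation of $\phi-\phi_R$ at the levels $\pm s$. It is
Lipschitz, and constant near each singularity. Therefore
$$\int_M|\nabla\psi|^2=\int_M\nabla\psi\cdot\nabla\phi\leq C\beta s\,.$$
The Dirichlet integral is conformally invariant, and $\psi$ has median
zero on $R$. By the Sobolev--Poincar\'e inequality
$\int_R\psi^4\leq C\beta^2s^2$. So the subset of $R$ where
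$|\phi-\phi_R|\geq s$ has measure $\leq C\beta^2/s^2$, and
$\int_R|\phi-\phi_R|\leq C\beta$. This gives the bound on $\tilde\phi$. By
the mean value theorem it also gives one point at which
$|\bar\phi'|\leq C\beta$. Since $\bar\phi''=-\bar\mu$,
(\ref{ineq:slope}) follows.

\step{2} We estimate $\tilde\phi$ on $Z$. Let
$$\Gamma(t,\theta)=-\frac1{2\pi}\log\bigl|1-e^{-2\pi|t|+2\pi i\theta}\bigr|
=\sum_{j\neq0}\frac{e^{-2\pi|jt|}}{4\pi|j|}e^{2\pi ij\theta}\,,$$
and extend $\mu$ by zero to $\RR\times\TT$. Then
$h=\tilde\phi-\Gamma*\mu$ is harmonic, $\bar h=0$, and
$\int_R|h|\leq C\beta$ on every ring. So $|h|\leq C\beta$ on the circles
$t=1/2$ and $t=T-1/2$. Expanding in a Fourier series we find
$$|h|+|\nabla h|\leq C\beta\bigl(e^{-2\pi t}+e^{-2\pi(T-t)}\bigr)
\qquad\text{for }1\leq t\leq T-1\,.$$
In particular $|h|\leq C$ on $Z$. The gradient of $\Gamma$ is locally in
$L^{7/4}$ and decays exponentially. Let $R_j$ be the consecutive rings of
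$Z$ which appear in the definition of $[\,\cdot\,]$. By Minkowski's
inequality,
\begin{equation}\label{ineq:grad}
\sum_j\|\nabla\tilde\phi\|_{L^{7/4}(R_j)}\leq C\beta\,.
\end{equation}

Next, $|\Gamma(x)|\leq\frac1{2\pi}\log^+(1/|x|)+Ce^{-|t|}$.
By~(\ref{ineq:ringmass}), the mass of $|\mu|$ within distance one of a
ring $R\subseteq Z$ is at most $3/10<2\pi/20$. Hence there is a
probability measure $\mu_R$ with
\begin{equation}\label{ineq:log}
|\tilde\phi(x)|\leq C+\frac1{20}\int\log^+\frac1{|x-y|}\,\dif\mu_R(y)
\qquad\text{for }x\in R\,.
\end{equation}
As in~\cite{bre-mer}, Jensen's inequality gives
$e^{s|\tilde\phi(x)|}\leq C^s\int(1+|x-y|^{-s/20})\,\dif\mu_R(y)$. Taking
$s=2$ and $s=21$, we obtain on $Z$
\begin{equation}\label{ineq:exp}
\int_\TT e^{2\tilde\phi(t,\theta)}\,\dif\theta\leq C\,,\qquad
\|e^{2\tilde\phi}\|_{L^{21/2}(R)}\leq C\,.
\end{equation}

\step{3} Let $Y=e^{2\tilde\phi}$. By~(\ref{ineq:exp}),
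$\overline{e^{2\phi}}=e^{2\bar\phi}\,\bar Y\leq Cr^2$. Moreover,
$e^{2\phi}-\overline{e^{2\phi}}=e^{2\bar\phi}(Y-\bar Y)$. Since
$\frac2{21}+\frac47=\frac23$, on each ring of $Z$ we have
$$\|Y-\bar Y\|_{L^{3/2}}+\|\nabla(Y-\bar Y)\|_{L^{3/2}}
\leq C\|\nabla Y\|_{L^{3/2}}\leq C\|\nabla\tilde\phi\|_{L^{7/4}}\,.$$
Together with~(\ref{ineq:slope}) and~(\ref{ineq:grad}), this
proves~(\ref{ineq:factor}).

\subsection{The Width}
We finish the proof of Theorem~\ref{thm:cover} by showing that
$r\leq C\beta^2w$.

Take a coordinate square $S$ of side $s=1/(4\beta)$ such that $3S$ lies in
$Z$ and meets a circle on which $e^{\bar\phi}=r$. By~(\ref{ineq:slope}),
$\bar\phi\geq\log r-C$ on $3S$. Consider a curve in $M$ which joins two
opposite sides of $S$. It has an initial arc in $3S$ whose projection on
one of the two axes covers an interval $J$ of length $s$. For $\xi\in J$
let $x(\xi)$ be the first point of this arc over $\xi$. For every $y$, the
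mean of $\log^+(1/|x(\xi)-y|)$ over $J$ is at most $C+\log(1/s)$. So by
Jensen's inequality and~(\ref{ineq:log}), the $g$-length of the curve is
at least
$$\int_Je^{\phi(x(\xi))}\,\dif\xi\geq
s\exp\Bigl(\frac1s\int_J\phi(x(\xi))\,\dif\xi\Bigr)\geq
\frac{cr}{\beta^2}\,.$$

Now take an open cover of $M$ with no point in three of its sets. By
Lebesgue's covering theorem, one of the sets meets two opposite sides of
$S$. Hence $w\geq cr/\beta^2$. \qed

\section{The Lower Bound on the Multiplicity}\label{sec:lower}
We construct the surfaces in Theorem~\ref{thm:convex} by smoothing the
quotient of the round sphere by a rotation of order $p$. The multiplicity
is kept by a transversality argument in the manner of Colin de
Verdi\`ere~\cite{cdv}.

\begin{proof}
Consider metrics $e^{2\phi(t)}(\dif t^2+\dif\theta^2)$ on
$\RR\times(\RR/2\pi\ZZ)$. The condition $K\geq0$ means that $\phi$ is
concave. Eigenfunctions of the form $y(t)e^{\pm ij\theta}$ come from the
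Sturm--Liouville problem
\begin{equation}\label{eqn:sl}
-y''+j^2y=\lambda e^{2\phi}y\,,\qquad\int(y'^2+j^2y^2)\,\dif t<\infty\,,
\end{equation}
whose eigenvalues are simple. The quotient of the sphere corresponds to
$\phi_\infty(t)=-\log(p\cosh(t/p))$. Its area is $4\pi/p$, and its
meridians have length $\pi$. For $\lambda=np(np+1)$ and $0\leq j\leq n$,
problem~(\ref{eqn:sl}) is solved by the associated Legendre function
$y_j=P_{np}^{jp}(\tanh(t/p))$. We normalize it by
$\int e^{2\phi_\infty}y_j^2=1$.

For $R>1$ choose a smooth concave function $\phi_R\leq\phi_\infty$, equal
to $\phi_\infty$ on $[-R,R]$ and to $\mathrm{const}-|t|$ for large $|t|$.
Let $\eta_0,\ldots,\eta_n\in C_c^\infty(-1,1)$. Since $\phi_\infty''<0$,
the function $\phi_R+\sum s_i\eta_i$ is concave for all $s\in\RR^{n+1}$ in
a small ball, which does not depend on $R$. For finite $R$ it defines a
smooth metric on the sphere, flat near the poles. Let $\Lambda_j(R,s)$ be
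the eigenvalue of~(\ref{eqn:sl}) for this function which has the same
ordinal number as $y_j$. Then $\Lambda_j(\infty,0)=\lambda$ and
$$\frac{\partial\Lambda_j}{\partial s_i}(\infty,0)
=-2\lambda\int\eta_i\,e^{2\phi_\infty}y_j^2\,\dif t\,.$$
The functions $y_j^2$ are real analytic, and behave like nonzero multiples
of $e^{-2j|t|}$ at infinity. So they are linearly independent on $(-1,1)$,
and we can choose the $\eta_i$ so that this Jacobian is the identity.

As $R\to\infty$, we have
$\int_{|t|>R}e^{2\phi_\infty}y^2\leq o(1)\bigl(\int y'^2+\int_{-1}^1y^2\bigr)$
uniformly in $y$. By the min-max principle,
$\Lambda_j(R,s)\to\Lambda_j(\infty,s)$ uniformly in $s$. Hence any
sufficiently small closed ball about the origin is mapped into itself by
$$s\mapsto\bigl(s_j-\Lambda_j(R,s)+\lambda\bigr)_{j=0}^n\,,$$
once $R$ is large. At a fixed point, which exists by Brouwer's theorem,
$\Lambda_j(R,s)=\lambda$ for all $j$. Thus $m(\lambda)\geq2n+1$.

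The diameter of a sphere of revolution is the length of its meridian. So
for a small ball and a large $R$, the diameter and the area are as close
as we wish to $\pi$ and $4\pi/p$.
\end{proof}

\end{document}
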